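\documentclass[letterpaper, 11pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\allowdisplaybreaks[2]

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\al}{\alpha}
\newcommand{\dl}{\delta}
\newcommand{\eps}{\varepsilon}
\newcommand{\ld}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\cj}{\overline}
\newcommand{\dx}{\partial_x}
\newcommand{\dt}{\partial_t}
\newcommand{\dd}{\partial}
\newcommand{\les}{\lesssim}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\spn}{span}
\numberwithin{equation}{section}

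\begin{document}

\title[Growth of Sobolev norms on the circle]
{On the growth of Sobolev norms for the nonlinear Schr\"odinger and generalized KdV equations on the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the quintic and higher power nonlinear Schr\"odinger equations on the circle have smooth solutions which start arbitrarily small in $H^s$ and later become arbitrarily large, for every $s>0$ other than $s=1$. This is the one-dimensional counterpart of a theorem of Colliander-Keel-Staffilani-Takaoka-Tao. The proof carries the small dispersion argument of Christ-Colliander-Tao and Oh-Wang over to the frequency side. We obtain the same result for the generalized KdV equation with an even power $p \geq 4$. For the quartic equation, this also gives norm inflation in $H^s(\T)$ for $0<s<\frac13$, well above the scaling critical regularity $-\frac16$.
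\end{abstract}

\maketitle

\section{Introduction}

We study the nonlinear Schr\"odinger equation (NLS) with a power nonlinearity on the circle $\T=\R/(2\pi\Z)$:
\begin{align}
\begin{cases}
i\dt u+\dx^2u=\pm|u|^{2k}u\\
u|_{t=0}=u_0,
\end{cases}
\quad (x,t)\in\T\times\R,
\label{NLS}
\end{align}
where $k\in\N$. By the conservation of mass and energy, a smooth solution which is small in $L^2$ or in $H^1$ stays small in the same norm. The cubic equation ($k=1$) is completely integrable, and its higher conservation laws give the same conclusion in $H^s$ for every $s\in\N$. Our aim is to show that, when $k\geq2$, this conclusion fails for every $s>0$ except $s=1$.

\subsection{Growth of Sobolev norms}

The growth of Sobolev norms measures the transfer of energy between distant frequencies. Bourgain \cite{BO96, BO00} raised the problem of exhibiting such growth for Hamiltonian PDEs on tori. For the defocusing cubic NLS on $\T^2$ and $s>1$, Colliander-Keel-Staffilani-Takaoka-Tao \cite{CKSTT} constructed solutions whose $H^s$-norm goes from an arbitrarily small size to an arbitrarily large one. Guardia-Kaloshin \cite{GK} estimated the time needed for the growth. Haus-Procesi \cite{HP} treated the quintic NLS on $\T^2$, and Guardia-Haus-Procesi \cite{GHP} treated all higher powers. See also \cite{Hani}, as well as \cite{GHHMP} for $0<s<1$ and \cite{GG} for certain irrational tori. All these constructions need at least two space dimensions.

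For \eqref{NLS} with $k\geq2$, polynomial upper bounds on the growth are known \cite{BO04, Soh, CKO}. In the other direction, Gr\'ebert-Thomann \cite{GT} and Haus-Thomann \cite{HT} found small solutions to the quintic equation in which a few modes exchange energy. The Sobolev norms of these solutions change by a bounded factor. Kuksin \cite{Kuksin} obtained growth by a large factor in the small dispersion regime, that is, for large initial data. Energy cascades on the circle are known for other models, such as the half-wave equation \cite{GeGr, Chen} and a quasilinear fractional NLS \cite{MM}, in which the dispersion is absent or weak. As far as we know, the analogue of the theorem in \cite{CKSTT} has remained open for \eqref{NLS}, for every $k\geq2$ and every $s>1$. We prove it here.

\begin{theorem}\label{THM:1}
Let $k\geq2$, and let $s>0$ with $s\ne1$. Fix either sign in \eqref{NLS}. Then, for each $\eps>0$, there are a time $T>0$ and a smooth solution $u$ to \eqref{NLS} on $\T\times[0,T]$ with
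\[
\|u(0)\|_{H^s(\T)}<\eps\qquad\text{and}\qquad\|u(T)\|_{H^s(\T)}>\eps^{-1}.
\]
\end{theorem}

The initial data are trigonometric polynomials. The solutions are global in the defocusing case, and also in the focusing case if $s>1$ and $\eps$ is small. As explained above, the theorem does not extend to $k=1$, $s=0$, or $s=1$.

\begin{remark}\rm
Theorem \ref{THM:1} implies the same statement on every flat torus $\R^d/\mathcal L$, rational or not. Indeed, if $\xi\neq0$ and $\xi\cdot\mathcal L\subset2\pi\Z$, then $|\xi|^{1/k}u(\xi\cdot x,|\xi|^2t)$ solves NLS on this torus, and its $H^s$-norm is comparable to that of $u$.
\end{remark}

\subsection{The dispersionless ODE}

Our starting point is the norm inflation argument of Christ-Colliander-Tao \cite{CCT}, in the periodic form given by Oh-Wang \cite{OW}. There, one observes a transfer of energy in an explicitly solvable ODE, in which the space variable is only a parameter. One then treats the coupling between different points, namely the dispersion, as a small perturbation. Lastly, a scaling turns growth by a large factor into growth from a small size to a large size. See \cite{SW} for a recent use of the same ODE.

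Applied directly to \eqref{NLS}, this argument gives small initial data only below the scaling critical regularity $\frac12-\frac1k$. Indeed, for small data in $H^s$ with $s>1$, the dispersion is much stronger than the nonlinearity, and the dynamics is governed by the resonant interactions. Our main observation is that the resonant system has a dispersionless limit of its own.

We index the frequencies by the points $\om$ of a grid $\{1,2,3,4\}^m$, in such a way that each line of the grid parallel to an axis is a resonance. Each mode then takes part in $m$ resonances. It gains from some of them and loses to the others. Let $\theta(\om)$ be the difference between these two numbers, divided by $m$. Since $\theta$ varies only by $O(\frac1m)$ along a line, amplitudes of the form $\rho(t,\theta(\om))$ decouple as $m\to\infty$, and the limiting equation is
\begin{align}
\dt\rho=\theta\rho^3.
\label{ODE0}
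\end{align}
Here, $\theta$ takes the place of the space variable and $\frac1m$ that of the small dispersion. By the law of large numbers, the $\dot H^s$-norm is concentrated near a single value of $\theta$. This value vanishes only when $s=1$, and we can otherwise arrange that it is positive. The blow-up of solutions to \eqref{ODE0} then gives growth by an arbitrarily large factor.

There is a further difficulty in one dimension. Six-wave interactions among many small modes are much weaker than the self-interaction of these modes, which pushes them out of resonance. We therefore use the resonances
\begin{align}
n_1+n_2+n_3=n_4+0+0,\qquad n_1^2+n_2^2+n_3^2=n_4^2+0^2+0^2,
\label{res}
\end{align}
with a large zero mode. The zero mode must rotate at the same rate as the small modes, even while it exchanges mass with them. We achieve this by adding five auxiliary modes with suitably chosen amplitudes. See Lemma \ref{LEM:back}.

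The reduction to a finite resonant system, and the use of products and of genericity in building the frequency set, come from \cite{CKSTT}. The solution $(2,2,-1,3)$ to \eqref{res} is, up to an affine change, the resonance studied in \cite{GT}. On the other hand, we use neither the toy model of \cite{CKSTT} nor any chain of heteroclinic orbits.

\subsection{Norm inflation for the generalized KdV equation}

The method also applies to real-valued solutions of the generalized KdV equation (gKdV):
\begin{align}
\begin{cases}
\dt u+\dx^3u+\dx(u^p)=0\\
u|_{t=0}=u_0,
\end{cases}
\quad(x,t)\in\T\times\R.
\label{KdV}
\end{align}
The scaling critical regularity is $\frac12-\frac2{p-1}$. Colliander-Keel-Staffilani-Takaoka-Tao \cite{CKSTT2}, improving on Staffilani \cite{Staf}, proved local well-posedness in $H^s(\T)$ for $s\geq\frac12$. For $p \geq 3$, this is the limit of analytic dependence on the data. Such a limit need not indicate any growth of norms: the defocusing modified KdV equation is globally well-posed in $L^2(\T)$ \cite{KT}. See \cite{Carles} for norm inflation for KdV in negative Sobolev spaces.

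\begin{theorem}\label{THM:2}
Let $p\geq4$ be even, and let $s>-\frac2{p-1}$ with $s\ne0,1$. Then, for each $\eps>0$, there are a time $T>0$ and a smooth mean-zero solution $u$ to \eqref{KdV} on $\T\times[0,T]$ with
\[
\|u(0)\|_{H^s(\T)}<\eps\qquad\text{and}\qquad\|u(T)\|_{H^s(\T)}>\eps^{-1}.
\]
If, in addition, $s<\frac1{p-1}$, then we can take $T<\eps$.
\end{theorem}

In particular, the solution map of the quartic gKdV is discontinuous at the origin in $H^s(\T)$ for $-\frac23<s<\frac13$, $s\neq0$, although the scaling critical regularity is $-\frac16$. Since this is a statement about norms, it is not affected by the usual renormalization of \eqref{KdV} by a spatial translation.

\begin{remark}\rm
As in \cite{CKSTT}, the solution depends on $\eps$. We do not construct a single solution with an unbounded orbit, and we give no upper bound on $T$ in Theorem \ref{THM:1}. Our argument does not cover \eqref{KdV} with odd $p$.
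\end{remark}

We take the $+$\,sign in \eqref{NLS} from now on. See Remark \ref{REM:sign} for the other sign.

\section{Resonant systems and product sets of frequencies}
\label{SEC:2}

We normalize the Sobolev norms by $\|f\|_{H^s}^2=\sum_n(1+n^2)^s|\widehat f(n)|^2$, where $f=\sum_n\widehat f(n)e^{inx}$. For $n\in\Q$, set
\[
e_n(x,t)=e^{i(nx-n^2t)}.
\]
If $f$ is a finite linear combination of exponentials in $(x,t)$, we write $\M[f]$ for its constant term, that is, its space-time average.

Let $q=k+1$. Given a finite set $\Lambda\subset\Q$ and $a\in\CC^\Lambda$, put
\[
U=\sum_{n\in\Lambda}a_ne_n\qquad\text{and}\qquad H(a)=\frac1q\M\big[|U|^{2q}\big].
\]
The {\it resonant system} on $\Lambda$ is
\begin{align}
i\dot a_n=\frac{\dd H}{\dd\cj{a_n}}=\M\big[|U|^{2k}U\,\cj{e_n}\big],\qquad n\in\Lambda.
\label{RS}
\end{align}
It conserves $H$ and the mass $\sum|a_n|^2$, so its solutions are global. We say that $\Lambda$ is {\it closed} if $\M[|U|^{2k}U\,\cj{e_n}]=0$ for all $a \in \CC^\Lambda$ and all $n\in\Q\setminus\Lambda$. Multiplying $\Lambda$ by a positive integer changes neither this property nor the system \eqref{RS}.

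The following averaging lemma is standard.

\begin{lemma}\label{LEM:ave}
Let $\Lambda\subset\Z$ be finite and closed, and let $a$ solve \eqref{RS}. Fix $T_0>0$ and an integer $s'\geq2$. Then, for small $\mu>0$, the solution $u$ to \eqref{NLS} with $u_0=\mu\sum a_n(0)e^{inx}$ exists on $[0,\mu^{-2k}T_0]$ and satisfies
\[
\Big\|u(t)-\mu\sum_{n\in\Lambda}a_n(\mu^{2k}t)e_n(\cdot,t)\Big\|_{H^{s'}}\leq C\mu^{2k+1}
\]
on this interval, with $C$ independent of $\mu$.
\end{lemma}

\begin{proof}
Let $U=\sum a_n(\tau)e_n(x,t)$. Since $\Lambda$ is closed, we have
\[
|U|^{2k}U=i\dd_\tau U+\sum_{n\in\Z}\sum_{\Phi\in\Z\setminus\{0\}}f_{n,\Phi}(\tau)e^{i\Phi t}e_n,
\]
where the sum is finite and each $f_{n,\Phi}$ is smooth. Set
\[
u_{\text{app}}=\mu U-\mu^{2k+1}\sum_{n,\Phi}\Phi^{-1}f_{n,\Phi}(\tau)e^{i\Phi t}e_n,\qquad\tau=\mu^{2k}t.
\]
Then $u_{\text{app}}$ solves \eqref{NLS} up to an error $O(\mu^{4k+1})$ in $H^{s'}$. Let $f=u-u_{\text{app}}$. As long as $\|f\|_{H^{s'}}\leq\mu$, the Duhamel formula and the algebra property of $H^{s'}$ give
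\[
\|f(t)\|_{H^{s'}}\les\mu^{2k+1}+\int_0^t\big(\mu^{2k}\|f(t')\|_{H^{s'}}+\mu^{4k+1}\big)dt'.
\]
The claim follows from Gronwall's inequality and a continuity argument.
\end{proof}

Next, we describe how to build large sets whose resonances are known. Let $\al\in\{2,3\}$ be the order of the dispersion and let $r\geq4$. We say that polynomials $P_1,\dots,P_r$ on $\R^D$ with rational coefficients form a {\it resonant family of order $\al$} if the following two conditions hold. All spans are real.

\begin{itemize}
\item[(R1)] There are signs $\iota_l=\pm1$ with $\sum_l\iota_lP_l=\sum_l\iota_lP_l^\al=0$. Up to multiples, the first identity is the only linear relation among the $P_l$.

\smallskip
\item[(R2)] If $L\in\spn\{P_l\}$ and $L^\al\in\spn\{P_l^\al\}$, then $L$ is a multiple of some $P_l$.
\end{itemize}

Let $\Omega_m=\{1,\dots,r\}^m$. The {\it line} $\ell_j(\om)$ through $\om\in\Omega_m$ consists of the $r$ points which agree with $\om$ outside the $j$th coordinate. We order these points by their $j$th coordinate. Define
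\[
P_\om(z_1,\dots,z_m)=\prod_{j=1}^mP_{\om_j}(z_j),\qquad z_j\in\R^D.
\]

\begin{lemma}\label{LEM:prod}
Let $P_1,\dots,P_r$ be a resonant family of order $\al$. Let $c\in\R^{\Omega_m}$ and $L=\sum_\om c_\om P_\om$.

\smallskip\noindent
\textup{(i)} If $L=0$, then $\sum_\om c_\om P_\om^\al=0$.

\smallskip\noindent
\textup{(ii)} If $L=0$ and $c\neq0$ has at most $r$ non-zero entries, then $c$ is supported on a line, on which it is a multiple of $(\iota_1,\dots,\iota_r)$.

\smallskip\noindent
\textup{(iii)} If $L^\al=\sum_\om c_\om P_\om^\al$, then $L=\kappa P_\om$ for some $\om\in\Omega_m$ and some $\kappa\in\R$ with $\kappa^\al=\kappa$.
\end{lemma}

\begin{proof}
Let $W=\spn\{P_l\}$, and identify $\spn\{P_\om\}$ with $W^{\otimes m}$. By (R1), there is a linear map on $W$ sending each $P_l$ to $P_l^\al$. Its $m$th tensor power $J$ sends each $P_\om$ to $P_\om^\al$. This proves (i).

We prove (ii) by induction on $m$. The case $m=1$ is (R1). Note that the $P_l$ are non-zero and pairwise non-proportional, and hence so are the $P_\om$. For $m\geq2$, write $L=\sum_lL_l\,P_l(z_m)$, where $L_l(z_1,\dots,z_{m-1})$ is formed from the slice $\{\om_m=l\}$ of $c$. By (R1), we have $L_l=\iota_lL_0$ for some polynomial $L_0$. If $L_0=0$, we apply the induction hypothesis to a non-zero slice. This slice has $r$ non-zero entries, so the other slices vanish. If $L_0\ne0$, then every slice is non-zero and thus has exactly one non-zero entry. The $r$ corresponding products in $z_1,\dots,z_{m-1}$ are all proportional to $L_0$, so they have the same index in $\Omega_{m-1}$. Hence $c$ is supported on a line in the $m$th direction and is proportional to $(\iota_l)$ there.

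To prove (iii), fix $j$ and freeze the variables other than $z_j$. By (R2), the resulting polynomial in $z_j$ lies in $\R P_l$ for some $l$. For each $l$, the values of the frozen variables for which this happens form an algebraic set. These $r$ sets cover the whole space, so one of them is the whole space. Thus, there is an index $\om_j$ such that
\[
L\in W^{\otimes(j-1)}\otimes\R P_{\om_j}\otimes W^{\otimes(m-j)}.
\]
Since this holds for every $j$, we obtain $L=\kappa P_\om$. Lastly, we have $\kappa P_\om^\al=JL=L^\al=\kappa^\al P_\om^\al$.
\end{proof}

We pass from polynomials to frequencies by evaluation. Given a finite family $\mathcal P$ of polynomials with rational coefficients and an integer $M\geq2$, consider the finitely many polynomials
\[
\sum_{P\in\mathcal P}c_PP\qquad\text{and}\qquad\Big(\sum_{P\in\mathcal P}c_PP\Big)^\al-\sum_{P\in\mathcal P}c_PP^\al,
\]
where $c_P\in\Z$ and $\sum|c_P|\leq M$. We call a rational point {\it generic} if each of these polynomials which vanishes at the point vanishes identically. Generic points are dense.

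\section{Proof of Theorem \ref{THM:1}}

As in \cite{CCT, OW}, the proof has three parts:
\begin{itemize}
\item[(a)] an explicit solution to a dispersionless ODE,
\item[(b)] the approximation of this solution by a solution to a weakly coupled system, which we then realize inside the resonant system \eqref{RS},
\item[(c)] a scaling argument.
\end{itemize}

\subsection{Approximation lemma}

We state the lemma in a form which also covers gKdV. Fix $r\geq4$ and $\beta,g_1,\dots,g_r\in\R$, and consider the system
\begin{align}
\dot w_\om=\frac1m\sum_{j=1}^mg_{\om_j}\prod_{\om'\in\ell_j(\om)\setminus\{\om\}}w_{\om'}^*+\frac{i\beta}m|w_\om|^2w_\om,\qquad\om\in\Omega_m.
\label{grid}
\end{align}
Each occurrence of $w^*_{\om'}$ stands for $w_{\om'}$ or $\cj{w_{\om'}}$, according to an arbitrary fixed rule. Given weights $\ld_1,\dots,\ld_r>0$, we write $\ld_\om=\prod_j\ld_{\om_j}$.

\begin{lemma}\label{LEM:approx}
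Suppose that $\sum_l\ld_lg_l>0$, and let $K>1$. Then, there is $t_0>0$ such that, for all sufficiently large $m$, the system \eqref{grid} has a solution on $[0,t_0]$ with
\begin{align}
\sum_\om\ld_\om|w_\om(t_0)|^2>K\sum_\om\ld_\om|w_\om(0)|^2>0.
\label{growth}
\end{align}
\end{lemma}

\begin{proof}
We may assume that $\sum_l\ld_l=1$. Set $\theta_*=\sum_l\ld_lg_l>0$. The dispersionless ODE
\[
\dt\rho=\theta\rho^{r-1},\qquad\theta\in\R,
\]
has the solution
\[
\rho(t,\theta)=\big(\theta_*+|\theta-\theta_*|-(r-2)\theta t\big)^{-\frac1{r-2}},\qquad0\leq t<\tfrac1{r-2}.
\]
Since $\theta\leq\theta_*+|\theta-\theta_*|$, the expression in parentheses is at least $(1-(r-2)t)\theta_*$, with equality at $\theta=\theta_*$. We can thus fix $t_0<\frac1{r-2}$ such that
\begin{align}
\rho(t_0,\theta_*)^2>K\rho(0,\theta_*)^2.
\label{A1}
\end{align}
On $[0,t_0]\times\R$, the function $\rho$ is bounded and uniformly Lipschitz in $\theta$. The implicit constants below are independent of $m$.

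Define
\[
\theta(\om)=\frac1m\sum_{j=1}^mg_{\om_j}\qquad\text{and}\qquad\rho_\om(t)=\rho(t,\theta(\om)).
\]
If $\om$ and $\om'$ lie on a line, then $|\theta(\om)-\theta(\om')|\les\frac1m$ and hence $|\rho_\om-\rho_{\om'}|\les\frac1m$. Since $\rho$ is real, the right-hand side of \eqref{grid} evaluated at $(\rho_\om)$ equals
\[
\theta(\om)\rho_\om^{r-1}+O(\tfrac1m)=\dot\rho_\om+O(\tfrac1m).
\]
Moreover, this right-hand side is Lipschitz on each ball of $\ell^\infty(\Omega_m)$, uniformly in $m$. Let $w$ solve \eqref{grid} with $w_\om(0)=\rho_\om(0)$. By Gronwall's inequality and a continuity argument, $w$ exists on $[0,t_0]$ for large $m$, and
\begin{align}
\sup_{0\leq t\leq t_0}\ \sup_\om|w_\om(t)-\rho_\om(t)|\les\tfrac1m.
\label{A2}
\end{align}

Under the probability measure $(\ld_\om)$, the coordinates $\om_j$ are independent and identically distributed. Hence $\theta(\om)$ has mean $\theta_*$ and variance $O(\frac1m)$. Together with \eqref{A2}, this gives
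\[
\sum_\om\ld_\om|w_\om(t)|^2=\rho(t,\theta_*)^2+O(m^{-\frac12})
\]
on $[0,t_0]$. Now \eqref{growth} follows from \eqref{A1}.
\end{proof}

\subsection{Choice of frequencies}

Let $r=4$ and
\[
P_1=z+z^2,\qquad P_2=1+z,\qquad P_3=-z,\qquad P_4=1+z+z^2.
\]
Their values at $z=1$ are $2,2,-1,3$. We have
\begin{align}
P_1+P_2+P_3=P_4\qquad\text{and}\qquad P_1P_2+P_2P_3+P_3P_1=0,
\label{B1}
\end{align}
and $P_1,P_2,P_3$ form a basis of the polynomials of degree at most two. This gives (R1) with $\al=2$ and $\iota=(1,1,1,-1)$.

The six products $P_lP_{l'}$, $1\leq l\leq l'\leq3$, span the five-dimensional space of polynomials of degree at most four. The second identity in \eqref{B1} is therefore the only relation among them. Hence, if $(c_1P_1+c_2P_2+c_3P_3)^2\in\spn\{P_l^2\}$, then $c_1c_2=c_2c_3=c_3c_1$. In this case, either at most one $c_l$ is non-zero or $c_1=c_2=c_3$. This proves (R2).

We also need a reflected copy of this family. Set $Q_l=P_4-P_l$ for $l=1,2,3$ and $Q_4=P_4$. The polynomials $Q_1=1$, $Q_2=z^2$, and $Q_3=(1+z)^2$ are linearly independent, and
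\begin{align}
Q_1+Q_2+Q_3=2Q_4,\qquad Q_1^2+Q_2^2+Q_3^2=2Q_4^2.
\label{B2}
\end{align}
Let $\Lambda$ consist of the {\it grid frequencies}
\[
n_\om=P_\om(z_1,\dots,z_m),\qquad\om\in\Omega_m,
\]
and the six {\it background frequencies}
\[
n_0=0,\qquad n_l=b\,Q_l(z_0)\quad(l=1,\dots,4),\qquad n_5=b'.
\]
We view them as polynomials in the parameters $(z_0,z_1,\dots,z_m,b,b')$, and evaluate them at a point which is generic with $\al = 2$ and $M=2q$. The resulting frequencies are distinct.

\begin{lemma}\label{LEM:freq}
\textup{(i)} Let $c\in\Z^\Lambda$ with $\sum|c_n|\leq2q$, and denote its entries by $c_\om$ and $c_0,\dots,c_5$. Then, $\prod_{n \in \Lambda}e_n^{c_n}\equiv1$ if and only if
\begin{align}
\sum_\om c_\om P_\om=0,\qquad(c_1,\dots,c_4)\in\Z\cdot(1,1,1,-2),\qquad c_5=0.
\label{B3}
\end{align}
In particular, the system \eqref{RS} is the same for all generic parameters.

\smallskip\noindent
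\textup{(ii)} The set $\Lambda$ is closed.
\end{lemma}

\begin{proof}
Write $L=\sum c_\om P_\om$ and $L'=\sum_{l=1}^4c_lQ_l(z_0)$, so that $\sum c_nn=L+bL'+b'c_5$.

(i) If the product is $1$, then this polynomial vanishes at the chosen point and hence identically. This gives \eqref{B3}. Conversely, \eqref{B3} implies $\sum c_nn=\sum c_nn^2=0$, by Lemma \ref{LEM:prod}\,(i) and \eqref{B2}.

(ii) Suppose that $\M[|U|^{2k}U\,\cj{e_{n'}}]\neq0$. Then $n'=\sum c_nn$ and $(n')^2=\sum c_nn^2$ for some $c\in\Z^\Lambda$ with $\sum|c_n|\leq2k+1$. By genericity, we have the polynomial identity
\[
(L+bL'+b'c_5)^2=\sum_\om c_\om P_\om^2+b^2\sum_{l=1}^4c_lQ_l^2+(b')^2c_5.
\]
Comparing the coefficients in $(b,b')$, we see that at most one of $L$, $L'$, $c_5$ is non-zero, and that
\[
L^2=\sum_\om c_\om P_\om^2,\qquad(L')^2=\sum_{l=1}^4c_lQ_l^2,\qquad c_5^2=c_5.
\]
Thus $c_5\in\{0,1\}$, and $L$ is either $0$ or some $P_\om$ by Lemma \ref{LEM:prod}\,(iii). As for $L'$, set $\tilde c_l=c_l$ for $l=1,2,3$ and $\tilde c_4=1-c_1-c_2-c_3-c_4$. Then
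\[
P_4-L'=\sum_{l=1}^4\tilde c_lP_l\qquad\text{and}\qquad(P_4-L')^2=\sum_{l=1}^4\tilde c_lP_l^2.
\]
By Lemma \ref{LEM:prod}\,(iii) with $m=1$, we have $P_4-L'\in\{0,P_1,\dots,P_4\}$, that is, $L'\in\{0,Q_1,\dots,Q_4\}$. In all cases, $n'\in\Lambda$.
\end{proof}

\subsection{Energy transfer for the resonant system}

The following proposition is the main step.

\begin{proposition}\label{PROP:main}
Let $k\geq2$, $s>0$, $s\neq1$, and $K>1$. Then, there are a finite closed set $\Lambda\subset\Z$, a solution $a$ to \eqref{RS}, and $T_0>0$ such that
\begin{align}
\sum_{n\in\Lambda}|n|^{2s}|a_n(T_0)|^2>K\sum_{n\in\Lambda}|n|^{2s}|a_n(0)|^2>0.
\label{C0}
\end{align}
\end{proposition}

Let us first see how the theorem follows from it by scaling.

\begin{proof}[Proof of Theorem \ref{THM:1}]
Apply Proposition \ref{PROP:main} with $K=4\eps^{-4}$, and set $A(t)^2=\sum|n|^{2s}|a_n(t)|^2$. Let $c=\frac{\eps}{2A(0)}$. For a large integer $N$, let $u$ be the solution in Lemma \ref{LEM:ave} with $\mu=cN^{-s-\frac1k}$ and $s'\geq s$. Then
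\[
u_N(x,t)=N^{\frac1k}u(Nx,N^2t)
\]
is a smooth solution to \eqref{NLS} on $\T\times[0,T_N]$, where $T_N=N^{-2}\mu^{-2k}T_0$. Since $s>0$, we have
\[
\|u_N(0)\|_{H^s}^2=c^2\sum_{n\in\Lambda}(N^{-2}+n^2)^s|a_n(0)|^2\longrightarrow\frac{\eps^2}4
\]
as $N\to\infty$. On the other hand, Lemma \ref{LEM:ave} gives
\[
\|u_N(T_N)\|_{H^s}\geq\frac c\mu\|u(\mu^{-2k}T_0)\|_{\dot H^s}\longrightarrow cA(T_0)>\eps^{-1}.
\]
It remains to take $N$ large.
\end{proof}

To prove Proposition \ref{PROP:main}, we expand the Hamiltonian in the grid modes. Write $U=B+V$, where
\[
B=\sum_{l=0}^5a_le_{n_l}\qquad\text{and}\qquad V=\sum_\om v_\om e_{n_\om}.
\]
Set
\[
\NN=\sum_\om|v_\om|^2\qquad\text{and}\qquad R=\sum_{\ell}v_{\ell(1)}v_{\ell(2)}v_{\ell(3)}\cj{v_{\ell(4)}},
\]
where $\ell$ runs over all the lines and $\ell(1),\dots,\ell(4)$ are the points of $\ell$. By Lemma \ref{LEM:freq}\,(i), the average of a monomial of degree at most $2q$ in $B,\cj B,V,\cj V$ is the product of the averages of its $B$-part and its $V$-part. By Lemma \ref{LEM:prod}\,(ii), the only non-zero moments of $V$ of degree between one and four are
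\[
\M[|V|^2]=\NN,\qquad\M[|V|^4]=2\NN^2-\sum_\om|v_\om|^4,\qquad\M[V^3\cj V]=6R,
\]
and the conjugate of the last one. The binomial theorem then yields
\begin{align}
H=E-H_2\sum_\om|v_\om|^4+2\Re(\Gamma R)+H_{\text{rem}},
\label{C1}
\end{align}
where every monomial in the polynomial $H_{\text{rem}}$ has degree at least five in $(v,\cj v)$, and
\begin{align*}
E&=H_0+H_1\NN+2H_2\NN^2,\\
H_j&=\frac1q\binom qj^2\M\big[|B|^{2(q-j)}\big],\qquad\Gamma=6\binom q3\M\big[B^{q-3}\cj B^{\,q-1}\big].
\end{align*}
The term $\Gamma$ is present because $q\geq3$.

We use polar coordinates $a_l=\sqrt{I_l}\,e^{i\varphi_l}$, $l=0,\dots,5$, and put
\[
\nu=(-1,1,1,1,-2,0),\qquad\mathbf e=(1,0,0,0,0,0),\qquad\psi=\nu\cdot\varphi.
\]
By \eqref{B3}, each monomial in $H_j$ has phase $d\psi$, and each monomial in $\Gamma$ has phase $d\psi-2\varphi_0$, for some $d\in\Z$. Hence $H_j$ and $e^{2i\varphi_0}\Gamma$ are functions of $(I,\psi)$, which do not depend on $m$. As trigonometric polynomials in $\psi$, they have non-negative coefficients. In particular, the real-valued function $E=E(I,\NN,\psi)$ is even in $\psi$. Moreover, $e^{2i\varphi_0}\Gamma>0$ when $\psi=0$ and $I_0>0$, since it contains a positive multiple of $I_0^{q-2}$.

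Given $I^*\in(0,\infty)^6$, define
\begin{align}
G(\xi,\eta,\psi)=E(I^*+\xi\nu-\eta\mathbf e,\ \eta,\ \psi)
\label{C2}
\end{align}
near the origin of $\R^3$. Here, $\xi$ measures the exchange of mass within the background, and $\eta$ is the mass moved from the zero mode to the grid.

\begin{lemma}\label{LEM:back}
There is $I^*\in(0,\infty)^6$, depending only on $k$, such that
\[
\nabla G=0,\qquad G_{\xi\xi}<0,\qquad G_{\psi\psi}<0,\qquad G_{\xi\xi}G_{\eta\eta}=G_{\xi\eta}^2
\]
at the origin.
\end{lemma}

The condition $G_\eta=0$ puts the zero mode in resonance with the grid, and the last condition keeps it there when $\NN$ changes. We prove Lemma \ref{LEM:back} in Appendix \ref{SEC:APP}.

\begin{proof}[Proof of Proposition \ref{PROP:main}]
Fix $I^*$ as in Lemma \ref{LEM:back}. Let $\gamma>0$ be the value of $e^{2i\varphi_0}\Gamma$ at $(I,\psi)=(I^*,0)$, and let $\beta=2H_2(I^*,0)/\gamma$. Both numbers are independent of $m$. Let $\sigma$ be the sign of $s-1$, and set
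\[
(g_1,\dots,g_4)=\sigma(-1,-1,-1,1),\qquad(\ld_1,\dots,\ld_4)=(4^s,4^s,1,9^s).
\]
The function $1-2(\frac49)^s-(\frac19)^s$ is strictly increasing and vanishes at $s=1$. Hence $\sum\ld_lg_l>0$. In the $j$th product in \eqref{grid}, we conjugate $w_{\om'}$ exactly when neither $\om_j$ nor $\om_j'$ equals $4$. With this rule, fix $m$, $t_0$, and $w$ as in Lemma \ref{LEM:approx}. In the following, the implicit constants may depend on these choices, but not on the small parameter $\dl>0$.

\smallskip\noindent
$\bullet$ {\bf Step 1:} Initial data.
\quad
Let $(a,v)$ solve \eqref{RS} with
\[
v(0)=\dl e^{\frac{i\sigma\pi}4}w(0),\qquad\varphi(0)=0,\qquad I(0)=I^*-\NN(0)\mathbf e.
\]
As long as all the $I_l$ are positive, we have $\dot I_l=\dd_{\varphi_l}H$ and $\dot\varphi_l=-\dd_{I_l}H$. By \eqref{B3}, $H$ depends on $\varphi_1,\dots,\varphi_5$ only through $\varphi_1+\varphi_2+\varphi_3-2\varphi_4$. Together with the conservation of mass, this shows that
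\[
I=I^*+\xi\nu-\NN\mathbf e,\qquad\text{where }\xi=I_1-I_1^*.
\]
Thus $E=G(\xi,\NN,\psi)$ along the solution. Set $T_0=t_0/(m\gamma\dl^2)$. We work on the largest subinterval of $[0,T_0]$ containing $0$ on which
\begin{align}
|\xi|+|\psi|\leq\dl\qquad\text{and}\qquad\|v\|_{\ell^\infty}\leq\dl\Big(1+\sup_{[0,t_0]}\|w\|_{\ell^\infty}\Big).
\label{boot}
\end{align}
On this interval, $\NN=O(\dl^2)$ and $I$ is close to $I^*$. By \eqref{C1}, both $H-E$ and its derivatives in $I$ are $O(\dl^4)$.

\smallskip\noindent
$\bullet$ {\bf Step 2:} The background stays close to its equilibrium.
\quad
Since $\nabla G(0)=0$, we have $H=G(0)+O(\dl^4)$ at $t=0$. The conservation of $H$ then gives $G(\xi,\NN,\psi)=G(0)+O(\dl^4)$. As $G$ is even in $\psi$, we have $G_{\xi\psi}(0)=G_{\eta\psi}(0)=0$. Taylor's formula, the signs in Lemma \ref{LEM:back}, and \eqref{boot} yield
\[
\xi^2+\psi^2\les\dl^2|\xi|+\dl^4+\dl(\xi^2+\psi^2).
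\]
Hence, for small $\dl$,
\begin{align}
|\xi|+|\psi|\les\dl^2.
\label{C3}
\end{align}

\smallskip\noindent
$\bullet$ {\bf Step 3:} The zero mode stays in phase with the grid.
\quad
Let $\Theta(t)=\int_0^t\dd_\NN E\,dt'$. From \eqref{C2} and the equations for $\varphi_l$, we have
\[
\dot\psi=-G_\xi(\xi,\NN,\psi)+O(\dl^4),\qquad\dot\Theta+\dot\varphi_0=G_\eta(\xi,\NN,\psi)+O(\dl^4).
\]
Set $\kappa_0=G_{\xi\eta}(0)/G_{\xi\xi}(0)$. By Lemma \ref{LEM:back}, the function $G_\eta-\kappa_0G_\xi$ and its gradient both vanish at the origin. Thus, \eqref{C3} implies
\[
\frac d{dt}\big(\Theta+\varphi_0+\kappa_0\psi\big)=O(\dl^4).
\]
Since $T_0\les\dl^{-2}$, we obtain $\Theta+\varphi_0=O(\dl^2)$. Consequently,
\begin{align}
e^{-2i\Theta}\Gamma=\gamma+O(\dl^2)\qquad\text{and}\qquad2H_2=\beta\gamma+O(\dl^2).
\label{C4}
\end{align}

\smallskip\noindent
$\bullet$ {\bf Step 4:} Dynamics on the grid.
\quad
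By \eqref{C1}, we have
\[
i\dot v_\om=\dot\Theta v_\om-2H_2|v_\om|^2v_\om+\Gamma\frac{\dd R}{\dd\cj{v_\om}}+\cj\Gamma\frac{\dd\cj R}{\dd\cj{v_\om}}+O(\dl^4).
\]
Define $\tilde w$ by
\[
v(t)=\dl e^{-i\Theta(t)+\frac{i\sigma\pi}4}\,\tilde w(m\gamma\dl^2t).
\]
After we divide the equation by $i\dl^3e^{-i\Theta+i\sigma\pi/4}$, a line $\ell_j(\om)$ with $\om_j=4$ contributes a product of three factors $\tilde w$, with the coefficient $\sigma e^{-2i\Theta}\Gamma$. A line with $\om_j\ne4$ contributes the product with two conjugated factors, with the coefficient $-\sigma e^{2i\Theta}\cj\Gamma$. By \eqref{C4}, $\tilde w$ therefore solves \eqref{grid} up to an error $O(\dl)$, and $\tilde w(0)=w(0)$. Gronwall's inequality gives $\tilde w=w+O(\dl)$.

For small $\dl$, this estimate and \eqref{C3} strictly improve \eqref{boot}. Hence they hold on all of $[0,T_0]$. In view of \eqref{growth}, we can fix $\dl$ so small that
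\begin{align}
\sum_\om\ld_\om|v_\om(T_0)|^2>K\sum_\om\ld_\om|v_\om(0)|^2>0.
\label{C5}
\end{align}

\smallskip\noindent
$\bullet$ {\bf Step 5:} Choice of the parameters.
\quad
By Lemma \ref{LEM:freq}\,(i), the solution just constructed does not depend on the generic parameters. Let $z_0,\dots,z_m\to1$ and $b,b'\to0$ through generic points. Then $|n_\om|^{2s}\to\ld_\om$. Since $s>0$, we also have $|n_l|^{2s}\to0$ for $l=0,\dots,5$. Hence \eqref{C5} implies \eqref{C0} for some generic choice of the parameters. The set $\Lambda$ is closed by Lemma \ref{LEM:freq}\,(ii). Multiplying it by a common denominator, we may assume that $\Lambda\subset\Z$.
\end{proof}

\begin{remark}\label{REM:sign}\rm
For the $-$\,sign in \eqref{NLS}, the right-hand side of \eqref{RS} changes sign. Since it is a polynomial with real coefficients, $\cj a$ solves the new system whenever $a$ solves \eqref{RS}. The rest of the proof is unchanged.
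\end{remark}

\section{On norm inflation for the generalized KdV equation}

We now prove Theorem \ref{THM:2}. Throughout this section, $e_n=e^{i(nx+n^3t)}$. Let $\Lambda\subset\Q\setminus\{0\}$ be finite and symmetric, and let $U=\sum a_ne_n$ with $a_{-n}=\cj{a_n}$. The resonant system for \eqref{KdV} is
\begin{align}
\dot a_n=-in\,\M[U^p\,\cj{e_n}],\qquad n\in\Lambda.
\label{RS2}
\end{align}
We call $\Lambda$ closed if $\M[U^p\,\cj{e_n}]$ vanishes identically for all $n\notin\Lambda\cup\{0\}$. Multiplying $\Lambda$ by a positive integer preserves this property and only rescales the time in \eqref{RS2}.

\begin{lemma}\label{LEM:ave2}
Lemma \ref{LEM:ave} holds for \eqref{KdV} and \eqref{RS2}, with $2k$ replaced by $p-1$.
\end{lemma}

\begin{proof}
Removing the oscillatory terms as before, we obtain a real-valued approximate solution $u_{\text{app}}=\mu U+O(\mu^p)$ with an error $O(\mu^{2p-1})$. Both bounds hold in every Sobolev norm. Let $f=u-u_{\text{app}}$. For $1\leq j\leq p$, we have
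\[
\big|\big\langle\dx(u_{\text{app}}^{p-j}f^j),f\big\rangle_{H^{s'}}\big|\les\mu^{p-j}\|f\|_{H^{s'}}^{j+1}.
\]
This follows from the Leibniz rule and the embedding $H^{s'}\subset W^{1,\infty}$, after one integration by parts in the term containing $\dx^{s'+1}f$. Hence, as long as $\|f\|_{H^{s'}}\leq\mu$,
\[
\frac d{dt}\|f\|_{H^{s'}}\les\mu^{p-1}\|f\|_{H^{s'}}+\mu^{2p-1}.
\]
Since a smooth solution persists while its $H^2$-norm is bounded, we conclude as before.
\end{proof}

\subsection{Choice of frequencies}

Let $\mathcal H=\{n\in\R^5:\sum n_l=0\}$ and $\mathcal C=\{n\in\mathcal H:\sum n_l^3=0\}$. This is the cone over the Clebsch cubic surface. It contains the point
\[
n^*=(1,5,-7,-8,9).
\]
At a complex singular point of the cone, all the $n_l^2$ are equal. Five such numbers have sum zero only if they all vanish. Thus the projective surface is smooth, and the cubic form $\sum n_l^3$ on $\mathcal H$ is irreducible. It follows that a polynomial on $\mathcal H$ which vanishes on a neighborhood of $n^*$ in $\mathcal C$ is divisible by this cubic form.

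Each point of $\mathcal H$ can be written uniquely as $X+Y$, with
\[
X=(y_1,-y_1,y_2,-y_2,0),\qquad Y=(0,y_3,-y_3,y_4,-y_4).
\]
Put $z=(y_1,\dots,y_4)$, $A_1=\sum X_l^2Y_l$, and $A_2=\sum X_lY_l^2$. Then we have $\sum(\kappa_1X_l+\kappa_2Y_l)^3=3\kappa_1\kappa_2(\kappa_1A_1+\kappa_2A_2)$. Hence the polynomial map
\[
P(z)=(P_1,\dots,P_5)(z)=\tfrac19(A_2X-A_1Y)
\]
takes values in $\mathcal C$. If $X+Y\in\mathcal C$, then $A_1=-A_2$ and $P(z)=\frac19A_2(X+Y)$. The point $n^*$ corresponds to $z^*=(1,-1,6,-9)$, where $A_2=9$. Thus $P(z^*)=n^*$, and the image of $P$ contains a non-zero multiple of each point of $\mathcal C$ near $n^*$. Consequently, a homogeneous polynomial on $\mathcal H$ which vanishes on the image of $P$ is divisible by $\sum n_l^3$.

Applied to linear forms, this gives (R1) with $\al=3$ and $\iota=(1,1,1,1,1)$. As for (R2), suppose that $(\sum_{l=1}^4c_lP_l)^3\in\spn\{P_l^3\}$. Using $n_1,\dots,n_4$ as coordinates on $\mathcal H$, we obtain an identity
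\[
\Big(\sum_{l=1}^4c_ln_l\Big)^3=\sum_{l=1}^4d_ln_l^3+d_0\Big(\sum_{l=1}^4n_l\Big)^3.
\]
Hence $c_l^2c_{l'}=d_0$ for all $l\ne l'$. If $d_0=0$, at most one $c_l$ is non-zero. Otherwise, all the $c_l$ are equal. This proves (R2).

Let $n_\om=P_\om(z_1,\dots,z_m)$ and
\[
\Lambda=\{\pm n_\om:\om\in\Omega_m\}\cup\{\pm b\},
\]
where $(z_1,\dots,z_m,b)$ is generic with $\al = 3$ and $M=p+1$. As in Lemma \ref{LEM:freq}, a product $e_b^{c_b}\prod e_{n_\om}^{c_\om}$ of at most $p+1$ factors equals $1$ if and only if $c_b=0$ and $L=\sum c_\om P_\om$ vanishes. Moreover, an identity
\[
(L+c_bb)^3=\sum_\om c_\om P_\om^3+c_bb^3
\]
forces $c_bL=0$, $c_b^3=c_b$, and, by Lemma \ref{LEM:prod}\,(iii), $L=0$ or $L=\pm P_\om$ for some $\om$. Hence $\Lambda$ is closed.

\subsection{Energy transfer and scaling}

Write $U=B+V$ with $B=2\Re(a_be_b)$ and $V=2\Re\sum v_\om e_{n_\om}$. As before, the averages factor into a $B$-part and a $V$-part. Since $\M[B^j\,\cj{e_b}]$ is a real multiple of $a_b$ and $\M[V^j]$ is real, \eqref{RS2} conserves $|a_b|$. We take $|a_b|=1$. The remaining equations are
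\[
\dot v_\om=-in_\om\sum_{j=0}^p\binom pj\M[B^{p-j}]\,\M[V^j\,\cj{e_{n_\om}}].
\]
The terms with odd $j$ vanish, because $p$ is even and the odd moments of $B$ are zero. For even $j$, each monomial in $V^j\,\cj{e_{n_\om}}$ has an odd number of factors, so its exponent vector $c$ is non-zero. By Lemma \ref{LEM:prod}\,(ii), the terms $j=0,2$ vanish, and only the lines through $\om$ contribute to $j=4$. Therefore,
\begin{align}
\dot v_\om=-in_\om\bigg(\gamma\sum_{j=1}^m\ \prod_{\om'\in\ell_j(\om)\setminus\{\om\}}\cj{v_{\om'}}+F_\om(v)\bigg),
\label{D1}
\end{align}
where $\gamma=24\binom p4\M[B^{p-4}]>0$, and $F_\om=O(|v|^6)$ is a polynomial which does not depend on the parameters.

The system \eqref{D1} makes sense for arbitrary real coefficients $n_\om$. We first take $n_\om=\prod_jn^*_{\om_j}$. With real cube roots and a sign $\sigma=\pm1$, substitute
\[
v_\om(t)=-i\sigma\dl\,n_\om^{-\frac13}\,w_\om(m\gamma\dl^3t).
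\]
Then \eqref{D1} becomes \eqref{grid} up to a term $O(\dl^2)$, with $r=5$, $\beta=0$, and
\[
g_l=\sigma\,(n_1^*\cdots n_5^*)^{-\frac13}(n_l^*)^{\frac53}.
\]
Moreover, $|n_\om|^{2s}|v_\om|^2=\dl^2\ld_\om|w_\om|^2$ with $\ld_l=|n_l^*|^{2s-\frac23}$. We have
\[
\sum_l\ld_lg_l=\sigma\,2520^{-\frac13}f(2s+1),\qquad f(y)=1+5^y-7^y-8^y+9^y.
\]
By Descartes' rule of signs for exponential sums, the number of real zeros of $f$ is at most the number of sign changes in its coefficients, which is two. These zeros are $y=1$ and $y=3$. Since $s\neq0,1$, we can choose $\sigma$ such that $\sum\ld_lg_l>0$.

Let $K=4\eps^{-4}$. By Lemma \ref{LEM:approx}, taking first $m$ large and then $\dl$ small, we obtain a solution to \eqref{D1} along which $\sum|n_\om|^{2s}|v_\om|^2$ grows by a factor greater than $K$. By the continuous dependence on the coefficients, this remains true for $z_1,\dots,z_m$ close to $z^*$. The modes $\pm b$ contribute the constant $2|b|^{2s}$ to $\sum_{n \in \Lambda}|n|^{2s}|a_n|^2$. We make it as small as we like by taking $b$ small if $s>0$ and large if $s<0$. Choosing generic parameters in this way and clearing denominators, we obtain a closed set $\Lambda\subset\Z\setminus\{0\}$ and a solution $a$ to \eqref{RS2} satisfying \eqref{C0} for some $T_0>0$.

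Define $A(t)$ and $c$ as in the proof of Theorem \ref{THM:1}. For a large integer $N$, set $\mu=cN^{-s-\frac2{p-1}}$. This tends to $0$ as $N\to\infty$, since $s>-\frac2{p-1}$. Let $u$ be the solution given by Lemma \ref{LEM:ave2} with $s' \geq s$. Then
\[
u_N(x,t)=N^{\frac2{p-1}}u(Nx,N^3t)
\]
is a smooth mean-zero solution to \eqref{KdV} up to the time
\[
T_N=N^{-3}\mu^{1-p}T_0=c^{1-p}T_0\,N^{(p-1)s-1}.
\]
As $u_N$ has no frequencies of size less than $N$, the ratio of its $H^s$- and $\dot H^s$-norms tends to $1$. Hence
\[
\|u_N(0)\|_{H^s}\longrightarrow\tfrac\eps2\qquad\text{and}\qquad\|u_N(T_N)\|_{H^s}\longrightarrow cA(T_0)>\eps^{-1}.
\]
If $s<\frac1{p-1}$, we also have $T_N\to0$. This proves Theorem \ref{THM:2}.

\appendix

\section{Construction of the background}
\label{SEC:APP}

We prove Lemma \ref{LEM:back}. The conditions involving $\psi$ hold for every $I^* \in (0, \infty)^6$. Indeed,
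\[
G(0,0,\psi)=H_0(I^*,\psi)=\sum_{d\geq0}C_d\cos(d\psi),
\]
where $C_d\geq0$ for all $d$, and $C_1>0$ because $q\geq3$. Hence $G_\psi(0)=0$ and $G_{\psi\psi}(0)<0$. From now on, we set $\psi=0$. We will take $I_5$ much larger than the other actions, so that only two terms in $E$ matter.

Let $\mathbf g$ be a rotation invariant complex Gaussian random variable with $\E|\mathbf g|^2=\NN$. Since $\E|\mathbf g|^4=2\NN^2$, the polynomials $qE$ and $\E\M[|B+\mathbf g|^{2q}]$ in $\NN$ agree up to a multiple of $\NN^3$. Let $B'=B-a_5e_{n_5}$. Since $c_5=0$ in \eqref{B3}, we obtain
\begin{align}
qE=\sum_{j=0}^q\binom qj^2I_5^{q-j}Z_j+O(\NN^3),\qquad Z_j=\E\M\big[|B'+\mathbf g|^{2j}\big].
\label{E1}
\end{align}
The last term does not affect the derivatives of $G$ of order at most two at the origin. Collecting the monomials with phase $\pm d\psi$, we write
\[
Z_j=\sum_{0\leq d\leq j/3}Z_{j,d}\,\Pi^d,\qquad\Pi=\sqrt{I_0I_1I_2I_3}\,I_4,
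\]
where $Z_{j,d}$ is a homogeneous polynomial of degree $j-3d$ in $(I_0,\dots,I_4,\NN)$. With $S=I_0+\dots+I_4+\NN$, we have
\[
Z_0=1,\qquad Z_1=S,\qquad Z_2=2S^2-\sum_{l=0}^4I_l^2,\qquad Z_{3,1}=2\cdot3!\cdot3=36.
\]
Note that $S$ is constant under the substitution in \eqref{C2}.

We need one cancellation. The polynomial $Z_{j,0}$ is the average of $Z_j$ over independent uniformly distributed phases $\varphi_0,\dots,\varphi_4$. In this average, $a_0+\mathbf g$ is rotation invariant with second moment $I_0+\NN$. Hence the part of $Z_{j,0}$ of degree one in $(I_0,\NN)$ is a multiple of $I_0+\NN$. It follows that
\begin{align}
(\dd_\NN-\dd_{I_0})Z_{j,0}\ \text{ has degree at most $j-2$ in $(I_1,\dots,I_4)$.}
\label{E2}
\end{align}

For $y,\zeta,\kappa>0$ and small $h>0$, we set
\[
I^*=\bigg(1,\ \frac y\kappa,\ \frac y\kappa,\ \frac\zeta{h^2},\ \frac1{h^2},\ \frac{4(q-2)^2\sqrt\zeta}{\kappa h^3}\bigg)
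\]
and $\tilde G(\xi,\eta)=q\binom q2^{-2}I_5^{2-q}\,G(\xi,\eta,0)$. Note that $36\binom q3^2\binom q2^{-2}=4(q-2)^2$. Thus, up to an additive constant, the terms $j\leq2$ and $(j,d)=(3,1)$ in \eqref{E1} contribute to $\tilde G$ the function
\begin{align*}
F={}&-(1-\xi-\eta)^2-2\Big(\frac y\kappa+\xi\Big)^2-\Big(\frac\zeta{h^2}+\xi\Big)^2-\Big(\frac1{h^2}-2\xi\Big)^2\\
&+\sqrt{1-\xi-\eta}\,(y+\kappa\xi)\sqrt{1+h^2\xi/\zeta}\,(1-2h^2\xi).
\end{align*}

Each remaining term is a constant multiple of $I_5^{2-j}Z_{j,d}\Pi^d$ with $j\geq3$ and $(j,d)\neq(3,1)$. We estimate its derivatives at $\xi=\eta=0$. We have $I_5^{2-j}=O(h^{3j-6})$ and $I_l=O(h^{-2})$ for $l\leq4$, while $\Pi$ and its derivatives are $O(h^{-3})$.

\smallskip\noindent
$\bullet$ {\bf Case (i)} $d\geq1$.
\quad
In this case, $j\geq4$. All the derivatives of order at most two are
\[
O\big(h^{3j-6}h^{-2(j-3d)}h^{-3d}\big)=O(h^{j+3d-6})=O(h).
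\]

\smallskip\noindent
$\bullet$ {\bf Case (ii)} $d=0$.
\quad
The $\xi$-derivative is $O(h^{3j-6}h^{-2(j-1)})=O(h^{-1})$. The second derivatives are $O(h^{3j-6}h^{-2(j-2)})=O(h)$. By \eqref{E2}, the $\eta$-derivative is also $O(h)$.

\smallskip
Differentiating $F$, we conclude that, at the origin,
\begin{align*}
\tilde G_\eta&=2-\tfrac y2+O(h),&h^2\tilde G_\xi&=4-2\zeta+O(h),\\
\tilde G_{\eta\eta}&=-2-\tfrac y4+O(h),&\tilde G_{\xi\eta}&=-2-\tfrac y4-\tfrac\kappa2+O(h),\\
\tilde G_{\xi\xi}&=-16-\tfrac y4-\kappa+O(h).
\end{align*}
Each of these five quantities is a Laurent polynomial in $h$, with coefficients smooth in $(y,\zeta,\kappa)$. By the estimates above, they are in fact polynomials in $h$. Hence the map
\[
(y,\zeta,\kappa,h)\longmapsto\big(\tilde G_\eta,\ h^2\tilde G_\xi,\ \tilde G_{\xi\xi}\tilde G_{\eta\eta}-\tilde G_{\xi\eta}^2\big)\Big|_{\xi=\eta=0}
\]
extends smoothly across $h=0$, where it equals
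\[
\Big(2-\frac y2,\ \ 4-2\zeta,\ \ 28+\frac{7y}2-\frac{\kappa^2}4\Big).
\]
This vanishes at $(y,\zeta,\kappa)=(4,2,\sqrt{168})$. Its Jacobian matrix in $(y,\zeta,\kappa)$ is triangular, with the non-zero diagonal entries $-\frac12$, $-2$, and $-\frac\kappa2$. By the implicit function theorem, the map has a nearby zero for every small $h>0$. At this zero, $\tilde G_{\xi\xi}=-17-\sqrt{168}+O(h)<0$. Fixing one such $h$ proves Lemma \ref{LEM:back}.

\end{document}
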